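\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=.85in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
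\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Self-similar energy cascade]{Self-Similar Energy Cascade for the Wave Kinetic Equation and its Spectral Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{EV}, Escobedo and Vel\'azquez constructed global weak solutions of the isotropic wave kinetic equation (WKE) for the three-dimensional cubic Schr\"odinger equation, and conjectured that their energy travels to infinite frequency in a self-similar manner. Kierkels and Vel\'azquez \cite{KV1,KV2} found candidate profiles, whose stability was left open even at the linearized level. In this article, we prove the conjecture for all data of finite mass $M$ and energy $E$ that are not purely singular. Every weak solution carries its energy at frequencies $|k|\sim(MEt)^{1/4}$, and the rescaled energy spectrum converges in total variation to one universal profile. No smallness, regularity, or uniqueness is assumed, and the solution may blow up and condense. As a consequence, we determine the long-time behavior of the isotropic spectral hierarchy: factorized data lead to asymptotically factorized solutions. The proof shows that the spectrum becomes radially decreasing in the limit, and that the limiting dynamics is a contraction on decreasing spectra.
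\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Wave turbulence theory aims to predict how weakly interacting dispersive waves redistribute their energy among frequencies \cite{ZLF,Naz}. For the cubic nonlinear Schr\"odinger equation (NLS) in three dimensions, the prediction is that the spectrum $n(t,k)$ obeys the \emph{wave kinetic equation}
\begin{equation}\label{eq:WKE}
\begin{split}
\partial_t n=\int_{(\R^3)^3}&\delta(k+k_1-k_2-k_3)\,\delta(|k|^2+|k_1|^2-|k_2|^2-|k_3|^2)\\
&\times\big[n_2n_3(n+n_1)-nn_1(n_2+n_3)\big]\,dk_1dk_2dk_3,
\end{split}
\end{equation}
where $n_i=n(t,k_i)$. The correlation functions of the spectrum should obey an infinite linear system, the \emph{spectral hierarchy}, which is solved by tensor powers of solutions of \eqref{eq:WKE} \cite{ES,CDR}.

The smooth regime is now well understood. Germain, Ionescu, and Tran \cite{GIT} proved local well-posedness of \eqref{eq:WKE}. Rosenzweig and Staffilani \cite{RS} proved local well-posedness of the hierarchy, so that factorized data stay factorized for a short time; see \cite{AMPT} for the inhomogeneous problem. Deng and Hani \cite{DH1,DH2} derived \eqref{eq:WKE} from the NLS on the whole lifespan of its smooth solution.

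However, this lifespan can be finite, and mass can then condense into a Dirac measure at $k=0$ \cite{EV}. Radial solutions continue as measures, and it is not known whether the continuation is unique. The transfer of energy to arbitrarily high frequencies takes infinite time. A general description of it must therefore deal with these weak solutions.

\subsection{The self-similarity conjecture}
Let $n(t,k)=f(t,x)$ with $x=|k|^2$, and set $g=\sqrt x f\,dx$. After multiplying time by a constant, \eqref{eq:WKE} takes the weak form
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int\vp\,dg=\iiint K\,\big[\vp(x_3)+\vp(x_4)-\vp(x_1)-\vp(x_2)\big]\,g(dx_1)g(dx_2)g(dx_3),
\end{equation}
where
\[
x_4\coloneqq x_1+x_2-x_3,\qquad K\coloneqq\frac{\min_{1\le i\le4}\sqrt{x_i}}{\sqrt{x_1x_2x_3}}\,\one_{x_4>0}.
\]
This equation makes sense for finite measures on $[0,\infty)$. It conserves the mass $M=\int dg$ and the energy $E=\int x\,dg$.

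Escobedo and Vel\'azquez \cite{EV}, following Lu's theory for the Boltzmann--Nordheim equation \cite{Lu1}, constructed global weak solutions. They proved that $g(t)\rightharpoonup M\delta_0$ unless the datum is supported on a lattice. The energy must then escape to infinity, and they bounded the speed of escape from above. They conjectured that the escape is asymptotically self-similar (see also Pomeau \cite{Pom}) and is governed by the collisions that involve the condensate. Keeping only these collisions, with $M=1$, gives the quadratic equation
\begin{equation}\label{eq:quad}
\frac{d}{dt}\int_0^\infty\vp\sqrt x\,F\,dx=\int_0^\infty\!\!\int_0^\infty D\vp(x,y)\,F(x)F(y)\,dxdy,
\end{equation}
where
\[
D\vp(x,y)\coloneqq\vp(x+y)+\vp(|x-y|)-2\vp(x\vee y).
\]
Kierkels and Vel\'azquez \cite{KV1} constructed solutions of \eqref{eq:quad} of the form $t^{-5/4}\Phi(x/\sqrt t)$. In \cite{KV2} they proved that the profiles are smooth with exponential tails, and noted that their stability is open even at the linearized level.

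Later work has gone in two directions. Staffilani and Tran \cite{ST1,ST2} proved energy transfer and condensation for more general dispersion relations, and Luo and Liu \cite{LL} studied condensation for quasilinear models. There are also stability theorems near stationary states of infinite mass and energy: the Kolmogorov--Zakharov spectrum \cite{CDG,Wang} and the Rayleigh--Jeans equilibria \cite{EM}. To the best of our knowledge, no finite-energy solution of \eqref{eq:weak} has been shown to approach a self-similar cascade.

\subsection{Informal account of main results}
We prove the conjecture. The precise statements are Theorems \ref{thm:main} and \ref{thm:hier}.

\begin{thm}[Informal main theorem]
There is a universal decreasing function $\Phi$ with the following property. For every nonzero radial function $n_0\ge0$ of finite mass and energy, every isotropic weak solution of \eqref{eq:WKE} with datum $n_0$ satisfies
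\[
n(t,k)\approx\frac{E}{(MEt)^{5/4}}\,\Phi\Big(\frac{|k|^2}{\sqrt{MEt}}\Big)\qquad\text{as }t\to\infty,
\]
with an error tending to zero in the energy norm. Every consistent isotropic solution of the spectral hierarchy with data $n_0^{\otimes m}$ approaches the tensor powers of the right-hand side.
\end{thm}

Thus, even if uniqueness fails after blow-up, all continuations have the same asymptotics. Eyink and Shi \cite{ES} proposed non-factorized solutions of the hierarchy as a source of intermittency; see also \cite[Section 5]{RS}. We show that, at fixed mass, the only randomness that survives in the isotropic cascade is that of the total energy.

\subsection{Comments on the proof}
The rescaled solutions are weakly compact, and their limits solve \eqref{eq:quad}. The difficulty is to identify the limits, because no uniqueness theorem is available for \eqref{eq:quad}. We use three ingredients.
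\begin{enumerate}[(i)]
\item \emph{A contraction.} On nonincreasing $F$, equation \eqref{eq:quad} strictly contracts the $L^1$ distance between the tails $\int_z^\infty\sqrt xF\,dx$. Monotonicity of $F$ gives the linearized equation for the tails a nonnegative kernel.
\item \emph{A monotone minorant.} Write $f=h+r$, with $h$ nonincreasing and $r\ge0$. In \eqref{eq:quad}, collisions of $h$ with itself keep it nonincreasing. Collisions of $h$ with $r$ do not, but they give $h$ more energy than must be discarded to restore monotonicity. We build such an $h$ for the cubic equation and show that it eventually holds all of the energy.
\item \emph{A comparison argument.} We must prove $h\le f$ for an arbitrary weak solution, whose collision rates may be infinite. We do so by an $L^1$ estimate for $(h-f)_+$, in which the unbounded terms cancel.
\end{enumerate}

Several tools come from elsewhere. The symmetrization in Lemma \ref{lem:sym} and its positivity on convex functions are due to Lu \cite{Lu2} and Escobedo and Vel\'azquez \cite{EV}. The relation between order preservation and $L^1$ contraction is that of Crandall and Tartar \cite{CT}, and distances between tails were used for coagulation equations by Fournier and Lauren\c{c}ot \cite{FL}. Combining rescaling with a strict contraction is standard for nonlinear diffusion \cite{Vaz}. Lemma \ref{lem:kato} is a Kato inequality, proved with a commutator estimate in the manner of DiPerna and Lions \cite{DL}.

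\subsection{Organization of article}
Section \ref{sec:MR} states the results. Section \ref{sec:col} collects estimates valid for all weak solutions. Section \ref{sec:min}, the core of the article, constructs the monotone minorant. Section \ref{sec:conv} proves the contraction and Theorem \ref{thm:main}. Section \ref{sec:SS} treats the hierarchy.

\subsection{Notation}
We write $a\wedge b=\min\{a,b\}$, $a\vee b=\max\{a,b\}$, and $a_+=a\vee0$. The letters $c,C$ denote positive constants that may change from line to line, and $A\lesssim A'$ means $A\le CA'$. Subscripts record dependence on parameters. Differential identities and inequalities in $t$ are understood after integration between any two times.

\section{Main results}\label{sec:MR}
We extend $K$ by continuity to the points where $x_4>0$ and exactly one of $x_1,x_2,x_3$ vanishes, and set $K=0$ if two of them vanish. A \emph{weak solution} is a vaguely continuous family $(g(t))_{t\ge0}$ of nonnegative measures on $[0,\infty)$, with locally bounded total mass, that satisfies \eqref{eq:weak} for all $\vp\in C_c^2([0,\infty))$. These are the global weak solutions with interacting condensate constructed in \cite{EV}.

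Let $\Df$ be the set of nonnegative measures on $[0,\infty)$ that have finite mass, finite energy, and nonzero absolutely continuous part. It contains $\sqrt xf_0\,dx$ whenever $n_0(k)=f_0(|k|^2)\ge0$ is a nonzero element of $L^1(\R^3,(1+|k|^2)dk)$.

\begin{thm}\label{thm:main}
Up to null sets, there is a unique nonincreasing $\Phi:(0,\infty)\to[0,\infty)$ with $\int x^{3/2}\Phi\,dx=1$ and $\int x^2\Phi^2dx<\infty$ such that $t^{-5/4}\Phi(x/\sqrt t)$ solves \eqref{eq:quad} for all $\vp\in C_c^2((0,\infty))$. Set
\[
G_{M,E}(t)\coloneqq\frac{E}{(MEt)^{5/4}}\,\Phi\Big(\frac{x}{\sqrt{MEt}}\Big)\sqrt x\,dx.
\]
If $g$ is any weak solution whose datum $g(0)\in\Df$ has mass $M$ and energy $E$, then
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\int_{[0,\infty)}x\,\big|g(t)-G_{M,E}(t)\big|(dx)=0.
\end{equation}
If moreover all moments of $g(0)$ are finite, then for every $\sigma\ge1$,
\begin{equation}\label{eq:mom}
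\lim_{t\to\infty}\,(MEt)^{-\frac{\sigma-1}{2}}\int x^\sigma g(t,dx)=E\int_0^\infty x^{\sigma+\frac12}\Phi\,dx\in(0,\infty).
\end{equation}
\end{thm}

The moment in \eqref{eq:mom} is the kinetic analogue of the squared $\dot H^\sigma$ norm, so \eqref{eq:mom} gives the exact growth of these norms.

We next define the isotropic spectral hierarchy, normalized to unit mass. Let $K_\vp(x_1,x_2,x_3)$ denote the integrand in \eqref{eq:weak}. A \emph{consistent solution} is a sequence of narrowly continuous families of symmetric probability measures $g^{(m)}(t)$ on $[0,\infty)^m$, such that $g^{(m)}$ is the marginal of $g^{(m+1)}$ and
\begin{equation}\label{eq:hier}
\frac{d}{dt}\int\prod_{i=1}^m\vp_i(x_i)\,dg^{(m)}=\sum_{j=1}^m\int K_{\vp_j}(x_j,x_{m+1},x_{m+2})\prod_{i\ne j}\vp_i(x_i)\,dg^{(m+2)}
\end{equation}
for all $\vp_i\in C_c^2([0,\infty))$. By the Hewitt--Savage theorem \cite{HS}, $g^{(m)}(t)=\int\nu^{\otimes m}\rho_t(d\nu)$ for a unique probability measure $\rho_t$ on the probability measures $\nu$ on $[0,\infty)$. Write $E(\nu)=\int x\,d\nu$.

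\begin{thm}\label{thm:hier}
Let $(g^{(m)})_{m=1}^\infty$ be a consistent solution such that $\rho_0$-almost every $\nu$ lies in $\Df$. For each $m$ with $\int E(\nu)^m\rho_0(d\nu)<\infty$,
\[
\lim_{t\to\infty}\int x_1\cdots x_m\,\Big|g^{(m)}(t)-\int G_{1,E(\nu)}(t)^{\otimes m}\rho_0(d\nu)\Big|(dx_1\cdots dx_m)=0.
\]
In particular, if the energy is $\rho_0$-almost surely constant, as it is for factorized data, then the solution is asymptotically factorized.
\end{thm}

\begin{remark}
Some hypothesis like $g(0)\in\Df$ is necessary, since $\delta_1$ is a stationary solution of \eqref{eq:weak}. We obtain no rate in \eqref{eq:main}, and we do not decide whether weak solutions are unique at finite times. The results concern the kinetic equation; its validity for the NLS after blow-up is a separate question.
\end{remark}

\section{The collision operator}\label{sec:col}
In Sections \ref{sec:col}--\ref{sec:conv}, $g$ is a weak solution with $g(0)\in\Df$. We write its Lebesgue decomposition as $g=\sqrt x f\,dx+g_s$.

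\subsection{Symmetrization}
Let $w\le y\le x$ be the increasing rearrangement of $(x_1,x_2,x_3)$. Here and below,
\[
d\coloneqq y-w.
\]
Define
\begin{equation}\label{eq:H}
H_\vp\coloneqq\frac{\vp(x+d)+\vp(x-d)-2\vp(x)}{\sqrt{xy}}+\sqrt{\frac{(w+y-x)_+}{wxy}}\,\big[\vp(w+y-x)+\vp(x)-\vp(w)-\vp(y)\big].
\end{equation}
The second term is omitted if $w+y\le x$, and $H_\vp=0$ if $y=0$.

\begin{lemma}\label{lem:sym}
Mass and energy are conserved. For every Lipschitz function $\vp$,
\begin{equation}\label{eq:sym}
\frac{d}{dt}\int\vp\,dg=\frac13\iiint H_\vp\,dg^{\otimes3},\qquad|H_\vp|\le\frac{2}{\sqrt{xy}}\min\big\{y\|\vp'\|_\infty,\ y^2\|\vp''\|_\infty\big\},
\end{equation}
where the norms may be taken over $[0,2x]$. If $\vp$ is convex, both terms in \eqref{eq:H} are nonnegative.
\end{lemma}
\begin{proof}
Average the integrand of \eqref{eq:weak} over permutations. The choices $x_3=w$ and $x_3=y$ both have $\min_ix_i=w$, and together give the first term of \eqref{eq:H}. The choice $x_3=x$ gives the second, in which $x-y\le w$ and $x-w\le y$. The bounds and the signs follow from Taylor's formula. Since $|H_\vp|\le2\|\vp'\|_\infty$, dominated convergence extends the identity to bounded Lipschitz $\vp$. Taking $\vp=1$, and $\vp=x\wedge R$ with $R\to\infty$, gives the conservation laws. Truncation then gives the general case.
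\end{proof}

Replacing $g(t)$ by $M^{-1}$ times the image of $g(Et/M^3)$ under $x\mapsto Mx/E$, we assume from now on that $M=E=1$. In particular,
\begin{equation}\label{eq:norm}
\int\sqrt x\,dg\le1,\qquad g([0,2])\ge\tfrac12.
\end{equation}

\subsection{A Kato inequality}
Let $\pi=\pi_t(dw,dy)$ be the image of $g\otimes g$ under $(x_1,x_2)\mapsto(x_1\wedge x_2,x_1\vee x_2)$, restricted to $y>0$. For $p>0$, set
\[
K_+(p)\coloneqq\sqrt{\frac{w\wedge p}{wy}},\qquad K_-(p)\coloneqq K_+(p-d)\one_{p>d},\qquad K_0(p)\coloneqq\sqrt{\frac{w\wedge p\wedge(w+y-p)_+}{wy}}.
\]
For $w=0$ we put $K_+=y^{-1/2}$ and $K_0=y^{-1/2}\one_{p<y}$. Then
\begin{equation}\label{eq:K}
K_-,K_0\le K_+\le y^{-1/2},\qquad K_0=K_+\ \text{ if }p<y,\qquad K_-=K_+=y^{-1/2}\ \text{ if }p>y.
\end{equation}

Fix $\vr\in(0,1)$ and split the triples according to whether their middle element exceeds $\vr$. Use \eqref{eq:weak} if it does and \eqref{eq:H} if it does not. In distributions on $p>2\vr$, this gives
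\begin{equation}\label{eq:split}
\partial_tg=\A_\vr(p^{-1/2}g)+\eta_\vr-\gamma_\vr\,g,
\end{equation}
where
\[
\A_\vr u(p)\coloneqq\int_{y\le\vr}\frac{u(p+d)+u(p-d)-2u(p)}{\sqrt y}\,d\pi,\qquad\gamma_\vr(p)\coloneqq\frac1{\sqrt p}\int_{y>\vr}(K_++K_--K_0)\,d\pi.
\]
The gain term $\eta_\vr$ is the image under $x_4$ of $Kg^{\otimes3}$, restricted to triples with middle element greater than $\vr$. It is a finite measure, and $\gamma_\vr$ is bounded and nonnegative on $p>2\vr$. The total jump rate in $\A_\vr$ may be infinite, but
\begin{equation}\label{eq:levy}
\int_{y\le\vr}\frac{d}{\sqrt y}\,d\pi\le\sqrt\vr.
\end{equation}

\begin{lemma}\label{lem:kato}
Let $\chi\ge0$ be bounded and Lipschitz, with $\chi(p)=0$ for $p\le4\vr$. Let $h(t,p)\ge0$ have uniformly bounded variation in $p$, with $\sqrt p\,h$ and $\sqrt p\,\partial_th$ in $L^\infty_tL^1_p$. Let $\eta(t,p)\ge0$ satisfy $\eta\,dp\le\eta_\vr$ on $p>2\vr$. Then $e\coloneqq(h-f)_+$ satisfies
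\[
\frac{d}{dt}\int\chi\sqrt p\,e\,dp\le\int_{\{e>0\}}\chi\big[\sqrt p\,\partial_th-\A_\vr h-\eta+\gamma_\vr\sqrt p\,f\big]dp+\int e\,\A_\vr\chi\,dp.
\]
\end{lemma}
\begin{proof}
Let $S$ be the expression in brackets, which is integrable on $p>2\vr$ by \eqref{eq:levy}. By \eqref{eq:split}, the measure $u=\sqrt p\,h\,dp-g$ satisfies
\[
\partial_tu\le\A_\vr(p^{-1/2}u)+S+C_\vr\,g_s.
\]
Denote mollification at scale $\delta\ll\vr$ by a subscript, and put $q^\delta=p^{-1/2}u_\delta$. On $p\ge3\vr$, the commutator $(p^{-1/2}u)_\delta-q^\delta$ has $L^1$ norm $O(\delta)$, and its derivative has $L^1$ norm $O(1)$. Its image under $\A_\vr$ therefore has norm at most $C\int_{y\le\vr}(d\wedge\delta)y^{-1/2}d\pi$ in $L^1(4\vr,\infty)$. This tends to zero with $\delta$. For $a>0$, convexity now gives
\[
\sqrt p\,\partial_t(q^\delta-a)_+\le\A_\vr(q^\delta-a)_++\one_{q^\delta>a}\big(S_\delta+C_\vr(g_s)_\delta\big)+o_{L^1}(1)\qquad\text{on }p\ge4\vr.
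\]
Multiply by $\chi$, integrate, and move $\A_\vr$ onto $\chi$.

As $\delta\to0$, we have $q^\delta\to h-f$ and $(g_s)_\delta\to0$ almost everywhere. Both $\sqrt p\,(q^\delta)_+$ and $\one_{q^\delta>0}(g_s)_\delta$ are bounded by $(\sqrt p\,h)_\delta$, which converges in $L^1$. We may thus pass to the limit for each $a$ such that $\{h-f=a\}$ is null in $(t,p)$. Let $a\to0$ along such values.
\end{proof}

\subsection{Positivity}
\begin{lemma}\label{lem:pos}
There is $t_0>0$ such that $f$ has a positive essential lower bound on every compact subset of $(0,t_0]\times(0,\infty)$.
\end{lemma}
\begin{proof}
Let $0\le\zeta\le1$ be Lipschitz with compact support in $(0,\infty)$. Apply Lemma \ref{lem:kato} to $h=a(t)\zeta(p)$, with $\vr$ small and $\chi=1$ within distance $\vr$ of the support of $\zeta$. This yields
\begin{equation}\label{eq:seed}
\frac{d}{dt}\int\sqrt p\,e\,dp\le\int_{\{e>0\}}\big[C_{\zeta,\vr}(|a|+|a'|)-\eta\big]dp.
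\end{equation}
Taking $a(t)$ to be a small multiple of $t-t_1$, we obtain the following implication. If $\eta_\vr\ge c\,dp$ on $[t_1,t_0]\times I$ for an open interval $I$ and all small $\vr$, then $f\gtrsim t-t_1$ on each compact subset of $I$.

Choose a constant $a>0$ and a density point $x_0>0$ of $\{f(0)\ge a\}$. Let $I_j=(x_0-j\ell,x_0+j\ell)$, and let $\zeta$ equal $1$ on $I_3$ and vanish outside $I_4$. For small $\ell$ we have $\int e(0)\,dp\le a\ell/100$. By \eqref{eq:seed} with $\eta=0$, there is $t_0>0$ such that $\int e(t)\,dp\le a\ell/20$ on $[0,t_0]$. So $f(t)\ge a/2$ on $I_3$, outside an exceptional set of measure at most $\ell/10$.

For $p\in I_1$, at least half of the pairs $(x_1,x_2)\in I_1^2$ are such that none of $x_1$, $x_2$, $x_1+x_2-p$ is exceptional. Hence $\eta_\vr\ge c\,dp$ on $[0,t_0]\times I_1$, and $f$ is locally bounded below on $(0,t_0]\times I_1$.

Finally, if $f$ is locally bounded below on $(0,t_0]\times I_j$, then $\eta_\vr$, and hence $f$, is locally bounded below on $(0,t_0]\times I_{3j}$. The same argument triples any interval about its center, within $(0,\infty)$. Iterating exhausts $(0,\infty)$.
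\end{proof}

\subsection{Location of the energy}
Set
\[
L\coloneqq8,\qquad W(t,z)\coloneqq\int(x\wedge z)\,g(t,dx),\qquad\gamma(t)\coloneqq2\Big(\int_{(L,\infty)}x^{-1/2}g(t,dx)\Big)^2.
\]
Since $K_\pm\le\sqrt{p/(wy)}$, the pairs with $w>L$ contribute at most $\gamma(t)$ to $\gamma_\vr(p)$.

\begin{lemma}\label{lem:apriori}
We have $\gamma\in L^1(0,\infty)$, and $g(t)\to\delta_0$ narrowly as $t\to\infty$. Moreover,
\begin{align}
\int_t^\infty g(t',[\tfrac34z,z])^2dt'&\le8W(t,z)\le8,&&z\ge8,\label{eq:shell}\\
W(t,z)&\le o(1)+C(z/\sqrt t)^{1/2},&&z>0,\label{eq:low}\\
\int(x-z)_+\,g(t,dx)&\le\int(x-\tfrac z2)_+\,g(0,dx)+Ct/z^2,&&z>0.\label{eq:high}
\end{align}
Here $C$ is absolute, and $o(1)\to0$ as $t\to\infty$, uniformly in $z$. In particular,
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\liminf_{t\to\infty}\int_{[\sqrt t/R,\,R\sqrt t]}x\,g(t,dx)=1.
\end{equation}
\end{lemma}
\begin{proof}
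Take $\vp=(\cdot-z)_+$, so that $\int\vp\,dg=1-W$. If $w\le2$ and $x,y\in[\frac34z,z]$, then $H_\vp\ge(x+y-w-z)/z\ge1/4$. With \eqref{eq:norm}, this proves \eqref{eq:shell}. Cover $(L,\infty)$ by the intervals $[\frac34z_j,z_j]$, where $z_j=8(4/3)^j$ and $j\ge0$. Minkowski's inequality gives $\|\gamma\|_{L^1}^{1/2}\lesssim\sum_jz_j^{-1/2}<\infty$.

The convergence to $\delta_0$ is known \cite[Theorem 3.2]{EV}; here is a short proof. Each $W(\cdot,z)$ is nonincreasing and the measures $g(t)$ are tight, so they converge narrowly to some $g_\infty$. For $\vp(x)=\exp(-x)$, the first term in \eqref{eq:H} is continuous and nonnegative, and its integral against $g^{\otimes3}dt$ is finite. It thus vanishes on the support of $g_\infty^{\otimes3}$. It is positive at $(w,y,y)$ when $w<y$, so $g_\infty=\delta_{x_*}$ for some $x_*$. Now $\int(x_*-x)_+\,dg$ is nondecreasing with limit zero, so it vanishes identically. Lemma \ref{lem:pos} forces $x_*=0$.

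For any $Z>0$, the monotonicity of $W$ and \eqref{eq:shell} give
\[
W(t,z)\le\frac2t\int_{t/2}^tW(t',z)\,dt'\le\sup_{t'\ge t/2}\int_{[0,L]}x\,g(t',dx)+\frac{CZ}{\sqrt t}+\frac zZ.
\]
The choice $Z=(z\sqrt t)^{1/2}$ proves \eqref{eq:low}.

For \eqref{eq:high}, let $\vp(0)=\vp'(0)=0$ and $\vp''=\frac2z\one_{[z/2,z]}$. Then $(\cdot-z)_+\le\vp\le(\cdot-\frac z2)_+$ and $H_\vp\le\frac4zy\one_{x>z/4}$. The integral of this bound against $g^{\otimes3}$ is at most $C/z^2$.
\end{proof}

\section{The monotone minorant}\label{sec:min}
In this section we prove that the spectrum is asymptotically nonincreasing.

\begin{prop}\label{prop:min}
There are $B>0$ and a function $h\ge0$ on $[0,\infty)\times(B,\infty)$, nonincreasing in the second variable, such that $h(t)\le f(t)$ almost everywhere for every $t$, and
\[
\lim_{t\to\infty}\int_B^\infty p^{3/2}h(t,p)\,dp=1.
\]
\end{prop}

\subsection{An evolution on monotone functions}
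Let $B\ge100L$ be an absolute constant, fixed in Lemma \ref{lem:energy}. Put $\iota_b=\one_{[0,b]}$ for $b\ge B$, and $\iota_b=0$ for $b<B$. Let $X$ be the Banach space of functions
\[
h=\int_{[B,\infty)}\iota_b\,\mu(db),\qquad\|h\|_X\coloneqq\int b^3|\mu|(db)<\infty.
\]
Let $\Kc\subset X$ be the closed cone where $\mu\ge0$. Its elements are nonincreasing and are equal to $\lambda\coloneqq h(0)$ on $[0,B]$. They satisfy $\|h\|_X=3\int p^2h\,dp$.

Fix $w\in[0,L]$. We define two elements of $X$. They will be lower bounds for the effect of a collision of $w$ with two layers of $h$, and of a collision of $w$ with one layer and a point $y$ of the remainder.

For $B\le a\le b$, put $\alpha=a-w$ and
\begin{align*}
R_{a,b}(p)&\coloneqq\min\{2\alpha,(b+\alpha-p)_+\}-4p\,\one_{p\le a}-2\alpha\,\one_{a<p\le b},\\
U_{a,b}(p)&\coloneqq\frac{R_{a,b}(p\vee B)}{\sqrt{p\vee B}}.
\end{align*}
Extend these symmetrically in $(a,b)$. For $w<y<b$ with $b\ge B$, put $b'=y\vee(b-d)$, so that $b/2\le b'<b$. Given a parameter $\kappa\in(0,1)$, set
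\[
V_{y,b}(p)\coloneqq\frac{\iota_{b'}(p)-\iota_b(p)}{\sqrt{b'}}+\one_{b\ge y+\kappa}\frac{\one_{b<p\le b+d}}{\sqrt p}+\one_{b\ge2y}\frac{\iota_y(p)}{\sqrt y}.
\]

Let $a\le b$. On $(a,b)$ we have $R_{a,b}(p)=-(p-b+\alpha)_+$, with $b-\alpha\ge0$. So $U_{a,b}$ is nonincreasing on each of $[0,a]$, $(a,b]$, and $(b,\infty)$. Its upward jumps at $a$ and $b$ are at most $4\sqrt a$. Therefore
\begin{equation}\label{eq:tangent}
U_{a,b}+4\sqrt a\,(\iota_a+\iota_b)\in\Kc,\qquad V_{y,b}+2\iota_b/\sqrt{b'}\in\Kc.
\end{equation}
Moreover, $|R_{a,b}|\lesssim a$, and $R_{a,b}$ vanishes unless $p\le a$ or $|p-b|\le a$. Together with $b-b'\le d\le y$, this gives
\begin{equation}\label{eq:size}
\int_0^\infty p^2|U_{a,b}|\,dp\lesssim a^2b^{3/2},\qquad\int_B^\infty p^2|V_{y,b}|\,dp\lesssim y\,b^{3/2},
\end{equation}
and hence
\begin{equation}\label{eq:Xsize}
\|U_{a,b}\|_X\lesssim\sqrt a\,b^3,\qquad\|V_{y,b}\|_X\lesssim b^3.
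\end{equation}

Given $h\in\Kc$ and a time $t$, define on $(0,\infty)$
\[
v\coloneqq f\wedge h,\qquad e\coloneqq h-v,\qquad r\coloneqq p^{-1/2}g-v\,dp\ge0.
\]
By \eqref{eq:norm}, $\int y\,r(dy)\le1$. Given a second parameter $\vep\in(0,1)$, set
\begin{equation}\label{eq:M}
\M\coloneqq\int_{[0,L]}g(dw)\bigg\{\iint U_{a,b}\,\mu(da)\mu(db)+2\int_{y>w\vee\vep}r(dy)\int_{b>y}V_{y,b}\,\mu(db)\bigg\}.
\end{equation}

By Lemma \ref{lem:pos}, $f$ is bounded below on $[t_0/2,t_0]\times[2B,6B]$. Hence the triples in $[2B,6B]^3$ contribute at least $s(t)\sqrt p\,\iota_{2B}\,dp$ to $\eta_\vr$, where $s$ is a positive multiple of $\one_{[t_0/2,t_0]}$. We let $h$ solve
\begin{equation}\label{eq:ode}
\partial_th=\M-\gamma(t)h+s(t)\iota_{2B},\qquad h|_{t=0}=0.
\end{equation}

This problem has a local solution in $\Kc$. Indeed, on $(\vep,\infty)$ the measure $r$ has mass at most $\vep^{-1/2}$ and is Lipschitz in $h$ for the total variation norm. By \eqref{eq:Xsize}, the right-hand side of \eqref{eq:ode} is therefore bounded and Lipschitz on bounded subsets of $\Kc$, uniformly in time. By \eqref{eq:tangent}, it lies in $\Kc$ after adding $C_1h$, with $C_1$ depending on the bounded set. Picard iteration with the integrating factor $\exp(C_1t)$, taking time integrals pointwise in $p$, produces the solution.

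Until further notice we work on a time interval on which $\int\sqrt p\,e\,dp\le1$. There $\int\sqrt p\,h\,dp\le2$, so
\begin{equation}\label{eq:boot}
\lambda+\int h\,dp+\int b^{3/2}\mu(db)\le C.
\end{equation}
By \eqref{eq:Xsize}, $\|h\|_X$ then grows at most exponentially, so the solution cannot cease to exist on such an interval. Also, $U_{a,b}(0)\le2(a\wedge b)$ and $V_{y,b}(0)\le\one_{y\ge B}$, whence
\begin{equation}\label{eq:M0}
\M(p)=\M(0)\le C\lambda\qquad\text{for }p\le B.
\end{equation}

\subsection{Comparison with the weak solution}
Let $\theta\in[0,1]$ be the density defined by $(1-\theta)g=\sqrt p\,v\,dp$. For a pair $(w,y)$ and $p>0$, put
\[
\theta_+\coloneqq\begin{cases}1,&p+d>w,\\ \theta(w),&p+d\le w,\end{cases}\qquad
\theta_-\coloneqq\begin{cases}1,&p-d>y,\\ \theta(y),&p-d\le y,\end{cases}\qquad
h^*\coloneqq\begin{cases}h(p-d),&p-d\ge\kappa,\\ h(p),&p-d<\kappa.\end{cases}
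\]
Define $\Nc$ by
\begin{equation}\label{eq:N}
\sqrt p\,\Nc(p)\coloneqq\int_{w\le L}\Big\{K_+\big[\theta_+h(p+d)-h(p)\big]+K_-\big[\theta_-h^*-h(p)\big]+K_0h(p)\Big\}d\pi.
\end{equation}
For $p>2\vr$, the part of this integral with $y\le\vr$ is exactly $\A_\vr h$, since $h$ is constant on $[0,B]$. In particular, the integral converges absolutely for almost every $p$.

We record two bounds:
\begin{equation}\label{eq:def}
\int_{w\le L}K_+(1-\theta_+)\,d\pi\le\lambda\sqrt p\,\one_{p\le L},\qquad\int K_-(1-\theta_-)\,d\pi\le2\lambda p.
\end{equation}
The first integrand vanishes unless $p\le L$ and $w>y/2$. To bound it, use $K_+\le\sqrt{p/(wy)}$, the inequality $(1-\theta(w))\pi\le2\lambda\sqrt w\,dw\,g(dy)$, and \eqref{eq:norm}. The second integrand vanishes unless $y<w+p$. To bound it, use $K_-\le y^{-1/2}$ and $(1-\theta(y))\pi\le2\lambda\sqrt y\,dy\,g(dw)$.

We first compare $\M$ with $\Nc$, and then $\Nc$ with the true collision operator.

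\begin{lemma}\label{lem:MN}
We have $\sqrt p\,(\M-\Nc)\le\Rc$ for a function $\Rc\ge0$ with
\[
\int\Rc\,dp\lesssim\int\sqrt p\,e\,dp+\sqrt\vep.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:def}, replacing $\theta_+$ by $1$ increases $\Nc$ by at most $\lambda^2\one_{p\le L}$. The diagonal $y=w$ is charged only at atoms of $g$. There $\theta=1$ and the integrand in \eqref{eq:N} is nonnegative, so we discard it. Off the diagonal,
\[
\pi=2g(dw)g(dy),\qquad\frac{g(dy)}{\sqrt y}=r(dy)+v(y)\,dy,\qquad\frac{\theta(y)g(dy)}{\sqrt y}=r(dy),\qquad\sqrt y\,K_+=\sqrt{\frac p{p\vee w}}.
\]
We have $h^*\ge h(p)$, and $h^*=h(p-d)$ if $p-d>y$. Using \eqref{eq:K}, we obtain
\begin{equation}\label{eq:Nlow}
\Nc\ge\int_{[0,L]}\frac{2g(dw)}{\sqrt{p\vee w}}\int_{y>w}\Big[S^1\,r(dy)+S^0\,(h-e)(y)\,dy\Big]-\lambda^2\one_{p\le L},
\end{equation}
where
\[
S^1\coloneqq h(p+d)+\one_{p>y}\big[h^*-2h(p)\big],\qquad S^0\coloneqq h(p+d)+\one_{p>y+d}\,h(p-d)-2\,\one_{p>d}\,h(p).
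\]
By monotonicity and \eqref{eq:boot}, both functions have $L^1(dp)$ norm $\lesssim y\wedge1$. We put into $\Rc$ the term containing $e$ and the part of the $r$-integral with $y\le\vep$. This is allowed because $\int_{y\le\vep}y\,r(dy)\le\sqrt\vep$.

\emph{The term with $r$.} The function $S^1$ is linear in $h$, so consider $h=\iota_b$. If $b\le y$, then $S^1\ge0$. If $b>y$, then $S^1=-1$ on $(b',b]$ and $S^1\ge0$ elsewhere. Furthermore, $S^1=1$ on $(b,b+d]$ if $b\ge y+\kappa$, and $S^1=1$ on $(0,y]$ if $b\ge2y$. Hence $S^1/\sqrt{p\vee w}\ge V_{y,b}$.

\emph{The term with $h$.} Let $u=h(w+\cdot)$, let $\tilde u$ be its even extension from $(0,\infty)$, and set
\[
Q(\xi)\coloneqq(\tilde u*\tilde u)(\xi)-4u(\xi)\int_0^\xi u.
\]
For $p>w$, a change of variables gives
\[
2\int_w^\infty S^0h(y)\,dy=Q(p-w)-4h(p)\int_p^{p+w}h\ \ge\ Q(p-w)-4w\,h(p)^2.
\]
Expanding in layers, $Q=\iint Q_{a,b}\,\mu(da)\mu(db)$. Here, for $a\le b$, $\alpha=a-w$, and $\beta=b-w$,
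\[
Q_{a,b}(\xi)=\min\{2\alpha,(\alpha+\beta-\xi)_+\}-4\xi\,\one_{\xi\le\alpha}-2\alpha\,\one_{\alpha<\xi\le\beta}.
\]
Comparing with the definition of $R_{a,b}$, we find
\begin{equation}\label{eq:RQ}
R_{a,b}(p)=Q_{a,b}(p-w)-4w\,\one_{p\le a}.
\end{equation}
For $p\le w$, we have instead $2\int_w^\infty S^0h\,dy\ge2\int_w^\infty h^2dy-4w\lambda^2$, while $R_{a,b}(w)=2\alpha-4w$. In both cases,
\[
2\int_w^\infty S^0h(y)\,dy\ge\iint R_{a,b}(p\vee w)\,\mu(da)\mu(db).
\]
Finally, $q\mapsto R_{a,b}(q)/\sqrt q+4\sqrt q$ is nonincreasing on $(0,B]$. So
\[
\frac{R_{a,b}(p\vee w)}{\sqrt{p\vee w}}\ge U_{a,b}(p)+2\,\one_{p\le L}.
\]
Since $\mu$ has mass $\lambda$ and $g([0,L])\ge1/2$, the extra term absorbs the last term of \eqref{eq:Nlow}.
\end{proof}

\begin{lemma}\label{lem:comp}
For each $T$ and $\kappa$, and all sufficiently small $\vep$, the solution of \eqref{eq:ode} exists on $[0,T]$ and satisfies $\int\sqrt p\,e\,dp\le C_{\kappa,T}\sqrt\vep$ there.
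\end{lemma}
\begin{proof}
It suffices to prove, under \eqref{eq:boot}, that
\begin{equation}\label{eq:gron}
\frac d{dt}\int\sqrt p\,e\,dp\le C_\kappa\int\sqrt p\,e\,dp+C\sqrt\vep.
\end{equation}
Gronwall's lemma and a continuation argument then conclude, since $e=0$ initially. To start and continue this argument, note that \eqref{eq:boot} only requires $\int\sqrt p\,h\,dp\le2$. This integral is continuous in time and is at most $1+\int\sqrt p\,e\,dp$. Times with $\lambda=0$ have $e=0$ and can be ignored.

\emph{Step 1: the gain term.} Consider the measure
\[
\sqrt{x_1}\,v(x_1)\,dx_1\,\big(\one_{x_2<x_1}+\theta(x_2)\one_{x_2\ge x_1}\big)\,g(dx_2).
\]
The sum of this measure and its reflection in the diagonal is at most $g\otimes g$, because its density off the diagonal is $1-\theta(x_1)\theta(x_2)$. Use this bound in $\eta_\vr$ for the triples with $\min\{x_1,x_2,x_3\}\le L$, and retain only those with $x_2\wedge x_3\le L$. These are disjoint from the triples that produce $s$. So Lemma \ref{lem:kato} applies with
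\[
\eta=s\sqrt p\,\iota_{2B}+\int_{w\le L,\ y>\vr}\big[K_+\theta_+v(p+d)+K_-\theta_-v(p-d)\one_{p-d>\vr}\big]d\pi.
\]
Omitting the last indicator changes $\eta$ by at most $\lambda\sqrt\vr$ in $L^1$.

Put $\tau(x)=1$ for $x\ge\kappa$, and $\tau(x)=h(x+d)/\lambda\le1$ for $0<x<\kappa$. For $p>d$ we then have
\[
v(p-d)\ge(\tau v)(p-d)=h^*-(\tau e)(p-d).
\]
On $\{e>0\}$ we have $f=h-e$. By \eqref{eq:ode} and \eqref{eq:N}, the bracket in Lemma \ref{lem:kato} is therefore bounded on this set, up to an $L^1$ error $C\sqrt\vr$, by
\begin{equation}\label{eq:bracket}
\sqrt p\,(\M-\Nc)+\int_{w\le L,\ y>\vr}\Big\{K_+\big[e(p+d)-e(p)\big]+K_-\big[(\tau e)(p-d)-e(p)\big]+K_0e(p)\Big\}d\pi.
\end{equation}

\emph{Step 2: cancellation.} Let $\chi$ increase linearly from $0$ at $4\vr$ to $1$ at $5\vr$, and be constant on either side. Integrate \eqref{eq:bracket} against $\chi$ over $\{e>0\}$. The two shifted terms are nonnegative, so their integrals may be extended to all $p$. Since $K_-(p+d)=K_+(p)$, they become
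\[
\int\chi(p-d)K_-(p)\,e(p)\,dp\qquad\text{and}\qquad\int\chi(p+d)K_+(p)\,\tau(p)e(p)\,dp.
\]
Replacing $\chi(p\pm d)$ by $\chi(p)$ costs at most $2\lambda\int y^{-1/2}(y\wedge5\vr)\,d\pi\le C\sqrt\vr$. By \eqref{eq:levy}, also $\int e\,\A_\vr\chi\,dp\le C\sqrt\vr$. The terms with $K_-$ now cancel, and we are left with
\begin{equation}\label{eq:left}
\frac d{dt}\int\chi\sqrt p\,e\,dp\le\int_{\{e>0\}}\chi\big[\sqrt p\,(\M-\Nc)+\Gamma e\big]dp+C\sqrt\vr,
\end{equation}
where
\[
\Gamma(p)\coloneqq\int_{w\le L}\big\{K_0+K_+(\tau(p)-1)\big\}d\pi.
\]
We have dropped the restriction $y>\vr$, since this integrand vanishes for $y\le\vr$ and $p\ge4\vr$.

\emph{Step 3: the remaining terms.} For $p\ge\kappa$ we have $\tau=1$, and $K_0=0$ unless $y\ge p/2$. Thus $\Gamma\le\sqrt{2/p}\le2\sqrt p/\kappa$.

For $p<\kappa$ we have $h(p)=h^*=\lambda$. Then \eqref{eq:N} and \eqref{eq:def} give $\lambda\Gamma\le\sqrt p\,(\Nc+3\lambda^2)$. Using $0\le e\le\lambda$ and \eqref{eq:M0}, we get
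\[
\sqrt p\,(\M-\Nc)+\Gamma e\le\Big(1-\frac e\lambda\Big)\sqrt p\,(\M-\Nc)+\sqrt p\,e\Big(\frac\M\lambda+3\lambda\Big)\le\Rc+C\sqrt p\,e.
\]
Insert these bounds in \eqref{eq:left}, apply Lemma \ref{lem:MN}, and let $\vr\to0$. This proves \eqref{eq:gron}.
\end{proof}

\subsection{The energy of the minorant}
For $Z\in[2B,\infty]$, let
\[
\vp_Z(p)\coloneqq(\sqrt p-\sqrt B)_+^2+(p-Z)_+.
\]
Here and below, terms containing $Z$ are omitted when $Z=\infty$. The function $\vp_Z$ is convex, vanishes on $[0,B]$, and is at most $2p$. The strict convexity of its first term will absorb the errors caused by $w\ne0$.

\begin{lemma}\label{lem:energy}
If $B$ is large enough, then
\[
\int\vp_Z\sqrt p\,U_{a,b}\,dp\ge cZ^3\one_{a\wedge b\ge3Z/4},\qquad\int\vp_Z\sqrt p\,V_{y,b}\,dp\ge c\,y^2\one_{b\ge2y>16B}-C\kappa y.
\]
\end{lemma}
\begin{proof}
Let $a\le b$ and $\psi=\vp_Z(w+\cdot)$. By \eqref{eq:RQ}, the first integral equals
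\[
\int_0^\infty\psi\,Q_{a,b}\,d\xi-4w\int_0^a\vp_Z\,dp\ \ge\ \int_0^\alpha\!\!\int_0^\beta D\psi(\xi,\xi')\,d\xi'd\xi-4La^2,
\]
and
\[
D\psi(\xi,\xi')=\int\big(\xi\wedge\xi'-|q-\xi\vee\xi'|\big)_+\,\psi''(dq).
\]
For the first summand of $\vp_Z$, keep only $\xi,\xi'\in[\frac34\alpha,\alpha]$ and $q\in(\alpha,\frac54\alpha]$. There the integrand is at least $\alpha/4$, and $\vp_\infty''(w+q)\gtrsim\sqrt B\,a^{-3/2}$. The contribution is at least $c\sqrt B\,a^{5/2}\ge cBa^2$. We fix $B$ so that this exceeds $4La^2$.

For the second summand, suppose $a\ge3Z/4$ and keep only $\xi,\xi'\in[\frac35Z,\frac7{10}Z]$. There it contributes at least $Z/5$ to $D\psi$. This proves the first inequality.

For the second, let $x\in[b',b]$. Then $x\le b'+d\le2b'$, so $(1+d/x)^2\ge1+d/b'\ge x/b'$. By convexity,
\[
\vp_Z(x+d)\ge(1+d/x)\,\vp_Z(x)\ge\sqrt{x/b'}\,\vp_Z(x).
\]
Also $x+d\in[b,b+d]$. If $b\ge y+\kappa$, the first two terms of $V_{y,b}$ therefore have a nonnegative total contribution. If $b<y+\kappa$, then $b-b'<\kappa$ and $b\le2y$, so they contribute at least $-C\kappa y$. The third term is nonnegative. It contributes at least $cy^2$ when $b\ge2y>16B$, since $\vp_Z(x)\ge x/4$ for $x\ge4B$.
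\end{proof}

We now remove the parameters $\kappa$ and $\vep$.

\begin{lemma}\label{lem:limit}
There is $h\ge0$ on $[0,\infty)\times(B,\infty)$, nonincreasing and right-continuous in $p$, with $h(t)\le f(t)$ almost everywhere for every $t$, and with the following property. Put $r=p^{-1/2}g-h\,dp$ and
\[
\Ec_Z(t)\coloneqq\int_B^\infty\vp_Z\sqrt p\,h\,dp,\qquad\Dc(t)\coloneqq\int_{(8B,\infty)}y^2h(t,2y)\,r(dy).
\]
Then $\Ec_Z$ is continuous, and for all $Z\in[2B,\infty]$,
\begin{equation}\label{eq:energy}
\frac{d}{dt}\Ec_Z\ge c\Big(s+\Dc+Z^3h(t,\tfrac34Z)^2\Big)-\gamma\,\Ec_Z.
\end{equation}
\end{lemma}
\begin{proof}
Let $h_j$ solve \eqref{eq:ode} with $\kappa=1/j$. By Lemma \ref{lem:comp}, we may choose $\vep$ so that $\int\sqrt p\,(h_j-f)_+\,dp\le1/j$ on $[0,j]$. Lemma \ref{lem:energy}, \eqref{eq:norm}, and \eqref{eq:boot} show that $h_j$, with its associated measure $r_j$, satisfies \eqref{eq:energy} up to an error $C/j$.

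By \eqref{eq:size} and \eqref{eq:boot},
\[
\int_B^\infty p^2|\M|\,dp\lesssim\int b^2\mu(db)\lesssim1+\int_B^\infty p^2h_j\,dp,
\]
uniformly in $j$. On bounded time intervals, the $h_j$ are thus uniformly bounded and uniformly Lipschitz in time, with values in $L^1((B,\infty),p^2dp)$. By the theorems of Helly and Arzel\`a--Ascoli, a subsequence converges in $L^1((B,\infty),p^{3/2}dp)$, locally uniformly in time.

Let $h$ be the right-continuous version of the limit. Then $h\le f$, and $\liminf h_j\ge h$ at every point. Moreover, $r_j\to r$ in total variation on $(B,\infty)$. Fatou's lemma gives \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:min}]
Take $h$ from Lemma \ref{lem:limit}. We have $\Ec_\infty\le1$, $\gamma\in L^1$, and $s\not\equiv0$. So \eqref{eq:energy} implies
\[
\Ec_\infty(t)\to\Ec_*\in(0,1],\qquad\int_0^\infty\Dc\,dt<\infty.
\]
Since $0\le p-\vp_\infty(p)\le2\sqrt{Bp}$ and $\int\sqrt p\,dg\to0$, also $\int p^{3/2}h\,dp\to\Ec_*$. We must show that $\Ec_*=1$.

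We first claim that
\begin{equation}\label{eq:spread}
\liminf_{t\to\infty}t^{5/4}h(t,z\sqrt t)>0\qquad\text{for every }z>0.
\end{equation}
Let $\Tc(t,Z)=\Ec_Z-\Ec_\infty=\int(p-Z)_+\sqrt p\,h\,dp$. Call $z$ \emph{good} if $\liminf_{t\to\infty}\Tc(t,z\sqrt t)>0$. All small $z$ are good, by \eqref{eq:low} and $\Ec_*>0$. By monotonicity,
\[
\Tc(t,z\sqrt t)\le(R\sqrt t)^{5/2}h(t,z\sqrt t)+\int_{p>R\sqrt t}p\,dg.
\]
So \eqref{eq:tight} shows that \eqref{eq:spread} holds for good $z$.

For such a $z$, integrate \eqref{eq:energy} over $[\frac9{10}t,t]$ with $Z=\frac54z\sqrt t$. Since $\Ec_\infty$ converges and $\gamma\in L^1$,
\[
\Tc(t,Z)\ge cZ^3\int_{9t/10}^th(t',\tfrac34Z)^2dt'-o(1).
\]
On this interval $\frac34Z\le z\sqrt{t'}$, so the right-hand side has a positive lower limit. Hence $\frac54z$ is good. Iterating proves \eqref{eq:spread}.

Suppose now that $\Ec_*<1$. By \eqref{eq:tight}, there is $R$ such that
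\[
\int_{[\sqrt t/R,\,R\sqrt t]}y^{3/2}\,r(dy)\ge\frac{1-\Ec_*}2
\]
for all large $t$. On this range, \eqref{eq:spread} gives $\sqrt y\,h(t,2y)\ge c_R/t$. Thus $\Dc(t)\gtrsim1/t$, which contradicts $\Dc\in L^1$.
\end{proof}

\section{Convergence to self-similarity}\label{sec:conv}

\subsection{Contraction}
A \emph{monotone solution} on a time interval is a function $F(t,x)\ge0$, nonincreasing and right-continuous in $x>0$, such that:
\begin{itemize}
\item $F$ solves \eqref{eq:quad} for all $\vp\in C_c^2((0,\infty))$;
\item $\int x^{3/2}F\,dx=1$ at all times;
\item $\int x^2F^2dx$ is locally integrable in time.
\end{itemize}
By Hardy's inequality,
\begin{equation}\label{eq:hardy}
\iint(x\wedge y)F(x)F(y)\,dxdy\le4\int x^2F^2dx.
\end{equation}
Define
\[
N_F(z)\coloneqq\int_z^\infty\sqrt x\,F\,dx,\qquad\dist(F,\tilde F)\coloneqq\|N_F-N_{\tilde F}\|_{L^1}\le\int x^{3/2}|F-\tilde F|\,dx.
\]

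\begin{prop}\label{prop:contr}
Let $F,\tilde F$ be monotone solutions on $[t_1,t_2]$, where $t_1<t_2$. Then $\dist(F(t),\tilde F(t))$ is nonincreasing. It is constant only if $F=\tilde F$.
\end{prop}
\begin{proof}
We have $D\vp(x,y)=\int_0^\infty\vp'(z)J_z(x,y)\,dz$, where
\[
J_z\coloneqq\one_{x+y>z}+\one_{|x-y|>z}-2\,\one_{x\vee y>z},\qquad\int_0^\infty J_z\,dz=0,\qquad\int_0^\infty|J_z|\,dz=2(x\wedge y).
\]
By \eqref{eq:hardy} and dominated convergence, \eqref{eq:quad} extends to Lipschitz $\vp$ with $\vp(0)=0$. So $\partial_tN_F(z)=\iint J_zF(x)F(y)\,dxdy$ in $L^1_{t,z}$.

Let $u=N_F-N_{\tilde F}$. By monotonicity, $F+\tilde F=\int\one_{(0,a)}\,\mu(da)$ with $\mu\ge0$. Since $J_z$ is symmetric,
\begin{equation}\label{eq:u}
\partial_tu(z)=\int\mu(da)\int_0^\infty(F-\tilde F)(x)\,\ell_a(x,z)\,dx,
\end{equation}
where
\[
\ell_a(x,z)\coloneqq\int_0^aJ_z(x,y)\,dy=\begin{cases}(x-|a-z|)_+,&x<z,\\-\min\{2z,(a+z-x)_+\},&x>z.\end{cases}
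\]
For almost every $t$, the integrand in \eqref{eq:u} is absolutely integrable in $(a,x,z)$, by \eqref{eq:hardy}.

The function $x\mapsto\ell_a(x,z)/\sqrt x$ is nondecreasing on $(0,z)$ and on $(z,\infty)$. Let $A_a(z,x)\ge0$ be its derivative there. Its jump at $x=z$ is $-\omega_a(z)$, where $\omega_a(z)=2(a\wedge z)/\sqrt z\le2\sqrt a$. For $z\ne a$ it vanishes near $x=0$ and near $x=\infty$. Since $\sqrt x\,(F-\tilde F)=-u'$, integration by parts gives
\[
\int_0^\infty(F-\tilde F)\,\ell_a\,dx=\int_0^\infty A_a(z,x)u(x)\,dx-\omega_a(z)u(z).
\]
Differentiating the identity $\int_0^\infty x^{-1/2}\ell_a(x,z)\,dz=0$ in $x$ gives $\int_0^\infty A_a(z,x)\,dz=\omega_a(x)$. Multiply \eqref{eq:u} by $\sgn u(z)$, and integrate first in $z$ and then in $a$. We obtain
\begin{equation}\label{eq:diss}
\frac d{dt}\|u\|_{L^1}=-\int\mu(da)\iint A_a(z,x)\big[|u(x)|-u(x)\sgn u(z)\big]\,dxdz\le0.
\end{equation}

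For $x>z$ we have $A_a\ge|\ell_a|/(2x^{3/2})$, and therefore
\[
\int A_a(z,x)\,\mu(da)\ge\frac1{2x^{3/2}}\int_{x-z}^{x+z}(F+\tilde F)\,dy.
\]
This is positive when $u(x)\ne0$, because then $F+\tilde F>0$ on $(0,x]$. Now $u$ is continuous, and $\int u\,dz=0$ because the energies agree. If $u\not\equiv0$, it takes both signs, and \eqref{eq:diss} is strict. So a constant distance must be zero.
\end{proof}

\subsection{Compactness}
Let $C_0$ be a large absolute constant. Let $\Sc$ be the set of monotone solutions on $(0,\infty)$ such that, for all $t,z>0$,
\begin{equation}\label{eq:S}
\begin{gathered}
\int(x\wedge z)\sqrt x\,F(t,x)\,dx+\int_t^\infty z^3F(t',z)^2dt'\le C_0(z/\sqrt t)^{1/2},\\
\int(x-z)_+\sqrt x\,F(t,x)\,dx\le C_0t/z^2.
\end{gathered}
\end{equation}
Monotonicity and unit energy give $F\le\frac52x^{-5/2}$. With \eqref{eq:S}, this already implies that $\int x^2F^2dx$ is locally integrable in time. Both $\Sc$ and $\dist$ are invariant under the scaling $F\mapsto\Lambda^{5/2}F(\Lambda^2t,\Lambda x)$.

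Define the rescaled measures $g_\Lambda$ by
\[
\int\vp\,dg_\Lambda(t)\coloneqq\Lambda\int\vp(x/\Lambda)\,g(\Lambda^2t,dx).
\]
Both $\Lambda^{-1}g_\Lambda$ and $x\,g_\Lambda$ are probability measures.

\begin{lemma}\label{lem:compact}
Every sequence $\Lambda\to\infty$ has a subsequence along which
\[
\int x\,\big|g_\Lambda(t)-\sqrt x\,F(t)\,dx\big|\to0\qquad\text{for all }t>0,
\]
for some $F\in\Sc$. Moreover, every sequence in $\Sc$ has a subsequence that converges in $L^1(x^{3/2}dx)$, at each $t>0$, to an element of $\Sc$.
\end{lemma}
\begin{proof}
Let $\vp\in C_c^2((0,\infty))$. Then $H_\vp$ vanishes when the largest variable $x$ is small, so $|H_\vp|\le C_\vp xy$ by \eqref{eq:sym}. Scaling and symmetry give
\begin{equation}\label{eq:resc}
\frac d{dt}\int\vp\,dg_\Lambda=\iiint\frac{H_\vp}{x_1x_2+x_2x_3+x_3x_1}\,\frac{g_\Lambda(dx_1)}\Lambda\ x_2\,g_\Lambda(dx_2)\ x_3\,g_\Lambda(dx_3),
\end{equation}
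with a bounded integrand. By Arzel\`a--Ascoli and \eqref{eq:tight}, along a subsequence $x\,g_\Lambda(t)$ converges narrowly on $(0,\infty)$, for each $t>0$, to a probability measure.

By Proposition \ref{prop:min}, $x\,g_\Lambda(t)$ differs by $o(1)$ in total variation from
\[
x^{3/2}\Lambda^{5/2}h(\Lambda^2t,\Lambda x)\,\one_{x>B/\Lambda}\,dx.
\]
By Helly's theorem and tightness, the limit has the form $x^{3/2}F\,dx$ with $F$ nonincreasing, and the convergence holds in total variation.

We have $\Lambda^{-1}g_\Lambda(t)\to\delta_0$ narrowly. The integrand in \eqref{eq:resc} is continuous at each point $(0,x_2,x_3)$ with $x_2,x_3>0$, where it equals $(x_2x_3)^{-3/2}D\vp(x_2,x_3)$. So $F$ solves \eqref{eq:quad}. The bounds \eqref{eq:S} follow from \eqref{eq:shell}--\eqref{eq:high}, monotonicity, and Fatou's lemma.

The second assertion is proved in the same way. Tightness comes from \eqref{eq:S}, and equicontinuity from the boundedness of $(xy)^{-3/2}D\vp(x,y)$.
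\end{proof}

\subsection{Uniqueness of the limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Weak solutions with data in $\Df$ exist \cite{EV}, so $\Sc$ is nonempty. Let
\[
\delta_*\coloneqq\sup\big\{\dist(F(t),\tilde F(t)):F,\tilde F\in\Sc,\ t>0\big\}\le2.
\]
By scaling and Lemma \ref{lem:compact}, the supremum is attained by some pair at $t=1$. The distance between this pair is nonincreasing and at most $\delta_*$, so it is constant on $[\frac12,1]$. Proposition \ref{prop:contr} gives $\delta_*=0$.

Thus $\Sc$ has exactly one element. It is invariant under scaling, so it equals $t^{-5/4}\Phi(x/\sqrt t)$ for a profile $\Phi$ as in the theorem. Any other such profile gives a monotone solution at constant distance from this one. By Proposition \ref{prop:contr}, it equals $\Phi$.

By Lemma \ref{lem:compact}, $x\,g_\Lambda(1)\to x^{3/2}\Phi\,dx$ in total variation as $\Lambda\to\infty$. Taking $\Lambda=\sqrt t$ gives \eqref{eq:main} for $M=E=1$. Undoing the normalization gives the general case.

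Finally, suppose that all moments of $g(0)$ are finite, and let $m_j(t)=\int x^j\,dg$. For $j\ge3$, apply \eqref{eq:sym} to Lipschitz functions increasing to $x^j$ with $0\le\vp''\le j^2x^{j-2}$. They satisfy $H_\vp\lesssim_jx^{j-2}y$, so
\[
m_j(t)\le m_j(0)+C_j\int_0^tm_{j-2}\,dt'.
\]
By induction, $m_j(t)\lesssim_j(1+t)^{(j-1)/2}$ for odd $j$. Each moment of $x\,g_\Lambda(1)$ is therefore bounded for $\Lambda\ge1$, and \eqref{eq:mom} follows by uniform integrability.
\end{proof}

\begin{remark}
Our profile belongs to the class studied in \cite{KV1,KV2}. Indeed, testing \eqref{eq:quad} with $x\wedge z$ gives $z^3\Phi(z)^2\lesssim zN_\Phi(z)$. By \eqref{eq:S}, $\Phi\lesssim z^{-5/4}$, so $\sqrt x\,\Phi$ is integrable. The same inequality then gives $\Phi\lesssim1/z$. Hence $2\sqrt x\,\Phi$ is a finite-mass profile in the normalization of \cite{KV2}. Such profiles are proved there to be smooth, strictly positive, and exponentially decaying.
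\end{remark}

\section{Super-statistical solutions}\label{sec:SS}
Following \cite{ES}, a solution of the hierarchy is called \emph{super-statistical} if it is an average of factorized solutions. In \cite[Section 5]{RS}, such a representation is deduced for short times from uniqueness. After blow-up we use instead the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, in the following form.

Let $(\mathsf b_i)_{i\in\N}$ be bounded Borel functions on $\R^\N$. Let $(\rho_t)_{t\in[0,T]}$ be a narrowly continuous family of probability measures on $\R^\N$. Suppose that
\begin{equation}\label{eq:cont}
\frac d{dt}\int\Psi\,d\rho_t=\sum_i\int\mathsf b_i\,\partial_i\Psi\,d\rho_t
\end{equation}
for all bounded $C^1$ functions $\Psi$ of finitely many coordinates with bounded gradient. Then there is a probability measure on $C([0,T];\R^\N)$ that has marginals $\rho_t$ and is concentrated on integral curves of $(\mathsf b_i)$.

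\begin{proof}[Proof of Theorem \ref{thm:hier}]
Choose a sequence $(\vp_i)$ that is dense in $C_c^2([0,\infty))$ for the $C^1$ norm. The map $\nu\mapsto(\int\vp_i\,d\nu)_i$ identifies the measures of mass at most one, with the vague topology, with a compact subset of $\R^\N$. Put $\mathsf b_i(\nu)=\iiint K_{\vp_i}\,d\nu^{\otimes3}$ on this set, and $\mathsf b_i=0$ elsewhere. Each $\mathsf b_i$ is bounded, by \eqref{eq:sym}.

The hierarchy \eqref{eq:hier} says that the Hewitt--Savage measures $\rho_t$ satisfy \eqref{eq:cont} for polynomials $\Psi$. Polynomial approximation on compact sets shows that $\rho_t$ is narrowly continuous and satisfies \eqref{eq:cont} in general.

Apply the superposition principle on each interval $[j,j+1]$, and concatenate by conditioning on the values at integer times. The resulting random curve lies in our compact set at rational times, and hence at all times. It satisfies \eqref{eq:weak} for every $\vp_i$, and hence for every test function by \eqref{eq:sym}. We have found a probability measure $\mathbb P$ on weak solutions such that
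\[
g^{(m)}(t)=\int g(t)^{\otimes m}\,\mathbb P(dg)\qquad\text{for all }t\ge0\text{ and }m\in\N.
\]

Under $\mathbb P$, the datum $g(0)$ has law $\rho_0$, so Theorem \ref{thm:main} applies almost surely. With $E=E(g(0))$, telescoping gives
\[
\int x_1\cdots x_m\,\big|g(t)^{\otimes m}-G_{1,E}(t)^{\otimes m}\big|\le mE^{m-1}\int x\,\big|g(t)-G_{1,E}(t)\big|\longrightarrow0.
\]
The left-hand side is at most $2E^m$. Dominated convergence completes the proof.
\end{proof}

\end{document}
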